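# Adversarial Faults in Circuits with Uncoded Inputs: Fundamental Limits and Recursive Coding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Boolean circuits in which an adversary overwrites a fixed fraction $\delta$ of the gates in every layer, and whose $n$ input bits arrive uncoded. Such a circuit can only be asked for answers that survive a change of about $\delta n$ input bits. Gál and Szegedy introduced this model in 1995 and gave efficient circuits for symmetric functions. We settle the general case. Every circuit of size $s$ can be compiled into one of size $\mathrm{poly}(n,s)$ that is correct under such faults whenever the original circuit is constant within Hamming distance $O(\delta n)$ of the input. This characterizes the complexity of every decision task in the model, up to a polynomial in the size and a constant factor in $\delta$. We also prove that the obvious approach cannot work: no faulty circuit, of any size, can reliably turn its input into a near-codeword. Our construction instead applies an error-reduction code recursively to the task of reading the input, and it tolerates bits whose values are never decided.

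## I. Introduction

Large computations run on components that sometimes fail. For independent failures, von Neumann's remedy is to carry each bit on a bundle of wires and to restore the bundles by majority votes [2], [3]. Repetition does little against worst-case failures, because an adversary who controls a small fraction of a layer can erase a whole bundle.

Coding offers much better protection, but known schemes assume that some part of the system is perfect. Yu, Maddah-Ali and Avestimehr [1] encode the operands of a matrix product, distribute the coded pieces to workers, and decode the results at a master. They show that the tolerance of any such scheme is governed by one number, the Hamming distance between the workers' results on inputs with different answers. Their encoder and master never err. In the circuits of Spielman [4] and of Anshu, Breuckmann, Golowich, Nguyen and Vazirani [5], every gate may err, but the input must be supplied already encoded.

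This paper drops both assumptions. The input is an arbitrary bit string, and an adversary overwrites a fraction $\delta$ of every layer, including the first. Gál and Szegedy [6] observed that one can still ask for *loose* computation, in which correctness is required only away from the boundary between the two answers. They achieved it for symmetric functions, with size $O(n)$ and depth $O(\log n)$. The question that remains is whether *every* task with an efficient circuit and a linear margin also has an efficient fault-tolerant circuit.

We prove that it does. The Hamming distance criterion of [1] therefore remains the right one when no component can be trusted.

Our scheme resembles the encode–distribute–decode pattern of [1], with two differences. The task given to a worker is merely to read its coded piece. The workers are recursive calls, run one after another, and each codes and splits its own piece again. Decoding reduces the error fraction by a large factor at each level, which offsets the faults at that level. Since the decoders must be local, we evaluate constant-size polynomials on the neighborhoods of an expander, whereas [1] uses the entangled polynomial code.

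A further obstacle has no counterpart for coded inputs. The adversary can keep a bit *undecided*, with its copies split between 0 and 1. We show that this rules out a fault-tolerant encoder, so a scheme for coded inputs cannot be converted by placing an encoder in front of it. We get around the obstacle by rounding undecided bits in many ways, most of which succeed.

The closest earlier results are [5] and [6]. For general circuits, [6] needs an input encoding that depends on the circuit and is built from the PCP theorem. The scheme of [5] uses a fixed input code and tolerates a $2^{-O((\log N)^{2/3})}$ fraction of faults on $N$ wires, with much smaller overhead than ours. We know of no earlier polynomial-size construction for general circuits with uncoded inputs, for any fixed $\delta>0$.

Several of our ingredients are borrowed:

- The local code is an error-reduction code in the sense of Spielman [7], built in the manner of Alon, Edmonds and Luby [8].
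- Restoring bundles with expanders is due to Pippenger [3], and hierarchies of error correction appear in Gács [9].
- Three-valued logic for undecided signals, and the safety of monotone circuits in that logic, come from the study of hazards and metastability [10], [11].
- Rounding at several thresholds is related to approximate agreement [12] and to the rounding of Saks and Zhou [13].
- The impossibility proof adapts the connectivity arguments for consensus [14], [15].

## II. System Model and Problem Formulation

A *layered circuit* has layers $0,1,\dots,T$. Layer 0 consists of the $n$ inputs. Each gate of layer $t\ge1$ computes a Boolean function of at most two gates of layer $t-1$, and fan-out is unrestricted. The last layer is the output, which is a single gate unless we say otherwise. The *size* is the total number of gates. An *ordinary circuit* has fan-in two and no faults, and need not be layered.

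**Definition 1.** In a *$\delta$-faulty run*, the layers are evaluated in order. After a layer with $w$ gates is evaluated, an adversary changes at most $\delta w$ of its values. This applies to layer 0 as well. The adversary knows the circuit and the input.

A *task* $f$ is a pair of disjoint nonempty sets $X_0,X_1\subseteq\{0,1\}^n$, where the required answer on $X_b$ is $b$. Following [1, Appendix B], its *Hamming distance* $d(f)$ is the least distance between a string in $X_0$ and a string in $X_1$.

**Definition 2.** The *faulty complexity* $S_\delta(f)$ is the least size of a layered circuit that outputs $b$ in every $\delta$-faulty run on every $x\in X_b$. The *margin complexity* $B_\theta(f)$ is the least size of an ordinary circuit that outputs $b$ on every string within distance $\theta n$ of $X_b$. Either quantity is infinite if no such circuit exists.

The problem is to determine $S_\delta(f)$ in terms of quantities that do not involve faults.

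## III. Main Results

**Theorem 1.** There are absolute constants $\delta_0>0$ and $C$ with the following property. From any ordinary circuit $F$ with $n$ inputs, one output and size $s$, one can construct in polynomial time a layered circuit $\hat F$ of size at most $(n+s)^C$. For every $\delta\le\delta_0$ and every $x$, if $F$ is constant on the Hamming ball of radius $C\delta n$ around $x$, then every $\delta$-faulty run of $\hat F$ on $x$ outputs $F(x)$.

*Remark 1.* One circuit serves for all $\delta\le\delta_0$. As an example, the edit distance between the two halves of the input changes by at most one per flipped bit. Hence, for every fixed $\varepsilon>0$, distinguishing edit distance at most $t$ from edit distance at least $t+\varepsilon n$ has polynomial-size circuits that tolerate a fraction $\Omega(\varepsilon)$ of faults per layer.

The next theorem shows that the hypothesis of Theorem 1 is necessary, apart from the constant in the radius.

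**Theorem 2.** For every task $f$ and every $\delta\le\delta_0$,
$$B_\delta(f)\;\le\;S_\delta(f)\;\le\;\bigl(n+B_{C\delta}(f)\bigr)^C .$$
The supremum of all $\delta$ with $S_\delta(f)<\infty$ is $\Theta(d(f)/n)$.

*Remark 2.* Loose computation of a total function $g$ with margin $\varepsilon$ is the task with $X_1=g^{-1}(1)$ and with $X_0$ the set of strings farther than $\varepsilon n$ from $X_1$. Theorem 2 applies to it for every $g$. The upper bound remains valid if layer 0 is exempt from faults.

Theorem 1 also removes the assumption of a perfect master from coded computing.

**Corollary 1.** Suppose that $N$ workers each return $b$ bits, and that an ordinary circuit of size $s$ recovers a given bit of the answer whenever at most $E$ workers are wrong. Then, for $\delta\le\delta_0$, a layered circuit of size at most $(bN+s)^C$ recovers that bit in every $\delta$-faulty run, whenever at most $E-C\delta bN$ workers are wrong.

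Indeed, changing $C\delta bN$ bits affects at most that many workers, so the decoder is constant on the required ball.

Our last result shows that a faulty circuit cannot first encode its input, even if it may alter a tenth of the bits.

**Theorem 3.** Let $0<\delta<1$, and let $n$ be sufficiently large in terms of $\delta$. There is no layered circuit with $N$ outputs, code $\mathcal C\subseteq\{0,1\}^N$ of minimum distance $D$, and map $\pi:\mathcal C\to\{0,1\}^n$ with the following property: every $\delta$-faulty run on every input $x$ ends at distance less than $(D-1)/2$ from a codeword $c$ such that $\pi(c)$ is within distance $n/10$ of $x$.

*Remark 3.* Theorem 3 places no limit on the size of the circuit or the rate of the code. It is consistent with Theorem 1 because $\hat F$ never commits to a single approximation of $x$. It evaluates $F$ on many approximations and combines the answers.

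Section IV proves Theorem 1 by designing a noisy recursive program. Section V shows how a circuit runs such a program. Section VI proves Theorems 2 and 3.

## IV. Recursive Coding Scheme

### A. Illustrating Example

This subsection is informal and is not used in the proofs.

A single bit is safe if its copies fill a constant share of the layer. To bring each of $n$ bits into this position, we might split the input in half, give one half the whole layer, and recurse. Each bit then passes through $\log n$ levels. The adversary destroys a fraction $\delta$ at each level, so nothing useful survives.

Suppose instead that we encode the string, cut the codeword into a constant number of pieces of half the original length, and recurse on each piece. Suppose also that the decoder divides the error fraction by 512. If the pieces are read with error fraction $\varepsilon$, then the string is read with error fraction $(\varepsilon+O(\delta))/512$. The error thus stays $O(\delta)$ at all levels, and the number of calls is polynomial.

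Two difficulties remain. The first is that waiting pieces must be kept somewhere. We encode them, together with everything that was already waiting, and hand the result to the current call to carry.

The second is that a bundle may have a fraction $\mu\approx1/2$ of ones. Every parity that involves it is then spoiled, and this damage would multiply from level to level. However, of the two tests $\mu>1/3$ and $\mu>2/3$, at most one is a close call. With $k$ thresholds we obtain $k$ versions of the bit, and at most one of them is undecided.

### B. Noisy Recursive Programs

We use strings over $\{0,1,*\}$, where $*$ means undecided. A *completion* of $u$ is a Boolean string that agrees with $u$ wherever $u$ is not $*$. For strings of length $\ell$, the *defect* is
$$\operatorname{def}(y,u)=\tfrac1\ell\,\bigl|\{i:\ u_i\ne *,\ y_i\ne u_i\}\bigr| .$$
It satisfies $\operatorname{def}(y,v)\le\operatorname{def}(y,u)+\operatorname{def}(u,v)$. For a set $U$, let $\operatorname{def}(y,U)=\min_{u\in U}\operatorname{def}(y,u)$.

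Fix integers $k,\Delta,\rho,r\ge2$ and a noise level $\eta$. A *register* is a string over $\{0,1,*\}$ whose length is a power of two. A *group* is a list of at most $\rho$ registers.

**Definition 3.** A *step* reads some registers and writes others, as follows.

1. Each position read presents $k$ *versions* in $\{0,1,*\}$. If the position is Boolean, all versions equal it. Otherwise the adversary chooses them, subject to at most one being $*$.
2. Each position written is assigned a fixed Boolean function of at most $\Delta$ versions. If this function takes one value on all completions of its arguments, the position receives that value. Otherwise the adversary chooses its value in $\{0,1,*\}$.
3. The adversary then alters at most $\eta\ell$ positions in each written register of length $\ell$.

A written register of length $\ell$ may depend only on registers of length at least $\ell/\Delta$.

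Steps use first versions unless we say otherwise. Copying a register increases its defect from any fixed string by at most $\eta$. Registers shorter than $1/\eta$ are never altered in item 3.

**Definition 4.** A *procedure of height 0* is one step from an input group to an output group. A *procedure of height $h\ge1$* consists of steps $\phi_0,\dots,\phi_r$, separated by $r$ calls to procedures of height $h-1$.

- Step $\phi_0$ reads the input group.
- For $t<r$, step $\phi_t$ writes a *saved* group and the input group of call $t+1$.
- For $t\ge1$, step $\phi_t$ reads the group saved by $\phi_{t-1}$ and the output group of call $t$.
- Step $\phi_r$ writes the output group.

A *program* is a sequence of procedures of equal height, each of which reads the output of the previous one.

A saved group suffers only the noise of the step that wrote it, however long the intervening call takes. The following lemma, proved in Section V, says that circuits can provide this guarantee.

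**Lemma 1.** For all $k,\Delta,\rho,r$ there are constants $c,C_1,\delta_1>0$ with the following property. Consider a program of $J$ procedures of height $H$, whose registers have length at most $L$, a power of two. Suppose that its input is one register of length $n$, and that one position of its final output is designated. Then one can construct a layered circuit with $n$ inputs and size at most $JLc^{H+1}$, in time polynomial in this bound, that simulates the program in the following sense.

For $\delta\le\delta_1$, every $\delta$-faulty run on $x$ determines an execution of the program with $\eta=C_1\delta$ whose input register $z$ satisfies $\operatorname{def}(z,x)\le\eta$. If the designated position is Boolean in this execution, the circuit outputs its value.

### C. A Local Code

We use a standard fact about expanders [16], [17]. For every $\lambda>0$ there is a degree $\kappa$ such that, for every $m$, one can construct in time $\mathrm{poly}(m)$ a $\kappa$-regular multigraph on $m$ vertices whose normalized adjacency matrix has norm at most $\lambda$ on vectors with zero sum.

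Let $B$ be a vertex set of density $\beta$ in this graph, and let $\beta_j$ be the fraction of the edges at $j$ that lead into $B$. Then $\beta_j$ has mean $\beta$ and variance at most $\lambda^2\beta$. Chebyshev's inequality gives
$$\Pr_j\bigl[\,|\beta_j-\beta|\ge\zeta\,\bigr]\le\lambda^2\beta/\zeta^2. \tag{1}$$

**Lemma 2.** For every $A\ge1$ there is a power of two $a\ge A$ such that the following holds when $k$ and $\Delta$ are large enough in terms of $A$. For every length $\ell$ there are steps $\mathrm{Enc}$ and $\mathrm{Dec}$, from length $\ell$ to $a\ell$ and back, and nonempty sets $\mathrm{Ref}(u)\subseteq\{0,1\}^{a\ell}$ for $u\in\{0,1,*\}^\ell$. Before the alterations of item 3, they satisfy:

1. If a fraction $\alpha$ of $u$ is $*$, then $\operatorname{def}(\mathrm{Enc}(u),\mathrm{Ref}(u))\le\alpha/A$.
2. If $\operatorname{def}(y,\mathrm{Ref}(u))=\varepsilon\le1/128$, then $\operatorname{def}(\mathrm{Dec}(y),u)\le\varepsilon/A$.

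On Boolean strings, both steps are ordinary functions of bounded fan-in, and $\mathrm{Ref}(u)=\{\mathrm{Enc}(u)\}$.

*Proof.* Take an expander on $\{1,\dots,\ell\}$ with $\lambda^2=1/(1024A)$ and degree $\kappa$. For Boolean $x$ and a vertex $j$, let $x_{j,1},\dots,x_{j,\kappa}$ be the bits of $x$ at the other ends of the edges at $j$. The *block* of $j$ is the table of values of the polynomial $\sum_e x_{j,e}\,t_e$ at all points $t\in\mathbb F_2^\kappa$. Two distinct tables differ in half of their entries. Let $E(x)$ be the concatenation of the $\ell$ blocks.

Choose a power of two $K\ge\kappa A$, and put $a=K2^\kappa$. Let $\mathrm{Ref}(u)$ consist of the words $E(x^1)\cdots E(x^K)$ in which every $x^v$ is a completion of $u$. The step $\mathrm{Enc}$ applies $E$ to each of the first $K$ versions of its input and concatenates the results. The step $\mathrm{Dec}$ replaces each block by a nearest table, which yields $\kappa K$ votes for each position, and takes the majority. Ties are broken by a fixed rule.

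For claim 1, let $x^v$ be a completion of version $v$ of $u$. It is also a completion of $u$. The $K$ versions contain at most $\alpha\ell$ stars in total, and each star affects at most $\kappa$ of the $K\ell$ blocks. All other blocks agree with $E(x^1)\cdots E(x^K)$. The defect is therefore at most $\kappa\alpha/K\le\alpha/A$.

For claim 2, fix a closest word of $\mathrm{Ref}(u)$. Call a block *bad* if $y$ differs from that word in at least a quarter of the block. Call a vertex *bad* if at least a quarter of its $K$ blocks are bad. The bad blocks have density at most $4\varepsilon$, so the bad vertices have density at most $16\varepsilon\le1/8$.

A block that is not bad is decoded correctly, whatever values its erroneous entries take. Suppose that $u_i\ne*$ and that fewer than a quarter of the edges at $i$ lead to bad vertices. Then more than half of the votes at $i$ equal $u_i$, so the output at $i$ is $u_i$. By (1) with $\zeta=1/8$, the positions with at least a quarter of their edges leading to bad vertices have density at most $64\lambda^2\cdot16\varepsilon=\varepsilon/A$. ∎

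We now fix the constants, in this order.

- Put $\gamma=1/512$.
- Apply Lemma 2 with $A=512$ to obtain $a_1,\mathrm{Enc}_1,\mathrm{Dec}_1,\mathrm{Ref}_1$.
- Put $r=2a_1\ge1024$ and $\rho=2r$.
- Apply Lemma 2 with $A=4r$ to obtain $a_2,\mathrm{Enc}_2,\mathrm{Dec}_2,\mathrm{Ref}_2$.
- Take $k$ and $\Delta$ large enough for both codes, with $\Delta\ge a_2r$.

For the rest of this section, assume that
$$r\eta\le\gamma. \tag{2}$$

### D. A Memory That Contains Undecided Cells

We store $r^h$ *cells* in a register of length $L_h=(a_2r)^h$. Every Boolean cell is preserved exactly, however many other cells are undecided.

For contents $c\in\{0,1,*\}^{r^h}$, define a set $T_h(c)$ of strings of length $L_h$. Put $T_0(c)=\{c\}$. For $h\ge1$, split $c$ into equal parts $c_1,\dots,c_r$. Let $T_h(c)$ be the union of the sets $\mathrm{Ref}_2(u_1\cdots u_r)$ over all strings $u_t$ over $\{0,1,*\}$ with
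$$\operatorname{def}(u_t,T_{h-1}(c_t))\le2\gamma\qquad(t=1,\dots,r).$$

A procedure *unpacks* if its first step applies $\mathrm{Dec}_2$ to its input and cuts the result into $r$ equal registers. The $t$-th register is copied along until it is given to call $t$. A procedure *packs* if it copies the results of its calls along, and its last step applies $\mathrm{Enc}_2$ to their concatenation.

**Lemma 3.** Let $h\ge1$.

1. If a procedure unpacks an input with defect at most $4\gamma$ from $T_h(c)$, then the input of call $t$ has defect at most $4\gamma$ from $T_{h-1}(c_t)$.
2. If a procedure packs, and each call $t$ returns a register with defect at most $\gamma$ from $T_{h-1}(c_t)$, then its output has defect at most $\gamma$ from $T_h(c)$.

*Proof.* For claim 1, choose $u=u_1\cdots u_r$ as in the definition of $T_h(c)$, such that the input has defect at most $4\gamma=1/128$ from $\mathrm{Ref}_2(u)$. By Lemma 2, the decoded string has defect at most $\gamma/r$ from $u$. Its $t$-th part therefore has defect at most $\gamma$ from $u_t$. This part is written at most $r$ times, which adds at most $r\eta\le\gamma$. The total defect from $T_{h-1}(c_t)$ is at most $\gamma+\gamma+2\gamma$.

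For claim 2, let $u_t$ be the $t$-th result as read by the last step. Its defect from $T_{h-1}(c_t)$ is at most $\gamma+r\eta\le2\gamma$. Hence $\mathrm{Ref}_2(u_1\cdots u_r)\subseteq T_h(c)$. By Lemma 2 with $\alpha\le1$, the output has defect at most $1/(4r)+\eta\le\gamma$ from this set. ∎

A *pass* is a procedure that unpacks and packs at every height $h\ge1$. It also carries a register of length 2, the *head*, into and out of each call. At height 0 it applies a Boolean map, which may depend on the cell, to the cell and the head.

To describe a pass, evaluate Boolean functions on $\{0,1,*\}$ by the usual rule: the value is $b$ if all completions give $b$, and is $*$ otherwise. Start from nominal contents $c$ and a nominal head value in $\{0,1,*\}^2$. Applying the maps to the cells in order, under this rule, gives new contents $c'$ and a new nominal head value.

Suppose that the actual input has defect at most $4\gamma$ from $T_h(c)$, and that the actual head has defect 0 from its nominal value. We claim that the output has defect at most $\gamma$ from $T_h(c')$, and that the head again has defect 0.

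For $h=0$, the cell has length one, so a defect below 1 is 0. The versions read therefore agree with all Boolean nominal values, and by (2) neither register is altered. The claim follows. For $h\ge1$, it follows by induction from Lemma 3.

Two passes execute any instruction $c_i\leftarrow g(c_j,c_l)$. The first copies $c_j$ and $c_l$ into the head, and the second writes the result. Thus any straight-line program on the cells can be run in three-valued logic, at two passes per instruction.

### E. Loading the Input

We may assume that $n=2^p$, by adding dummy inputs that are fixed to zero and ignored by $F$. This at most doubles $n$. Put
$$q=p\log_2r+2,\qquad H=p+q+e,$$
where $e\ge1$ will be chosen later.

The *loading procedure* has height $H$. We index its calls by words $\nu$ over $[r]=\{1,\dots,r\}$, with the root indexed by the empty word. Let $z_\nu$ be the input register of call $\nu$. The procedure acts as follows.

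- **At depth $j<p$,** the input has length $n/2^j$. The first step applies $\mathrm{Enc}_1$ and cuts the result into $r=2a_1$ registers of length $n/2^{j+1}$, one for each call.
- **At depth $p\le j<H$,** the input has length one. The first $r/2$ calls receive its first version, and the others receive its second version.
- **At depth $H$,** the input is copied to the output.

Pieces are copied along until they are needed, and every call of depth less than $H$ packs its results. By Lemma 3 and induction, the root returns a register with defect at most $\gamma$ from $T_H(c)$, where
$$c=(z_\nu)_{\nu\in[r]^H}.$$

We show that the values at depth $p$ determine an approximation of $x$, however their stars are resolved. Given a Boolean family $(x_\nu)_{\nu\in[r]^p}$, define
$$x_\nu=\mathrm{Dec}_1(x_{\nu1}\cdots x_{\nu r})$$
for words $\nu$ of length $p-1,\dots,0$ in turn, with no noise. Let $\mathcal D\bigl((x_\nu)_{\nu\in[r]^p}\bigr)$ be the string obtained at the root.

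**Lemma 4.** Suppose that the input $z$ of the root satisfies $\operatorname{def}(z,x)\le\eta$, where $x$ is Boolean. Then $\mathcal D$ maps every completion of $(z_\nu)_{\nu\in[r]^p}$ to a string within Hamming distance $(r+1)\eta n$ of $x$.

*Proof.* Let $\alpha_\nu$ be the fraction of stars in $z_\nu$, and let $\varepsilon_\nu=\operatorname{def}(x_\nu,z_\nu)$. Write $\bar\alpha_j$ and $\bar\varepsilon_j$ for their averages over depth $j$.

For $\nu$ of depth less than $p$, each piece is written at most $r$ times before it is used. Lemma 2 gives
$$\operatorname{def}\bigl(z_{\nu1}\cdots z_{\nu r},\,\mathrm{Ref}_1(z_\nu)\bigr)\le\gamma\alpha_\nu+r\eta. \tag{3}$$
Reference words are Boolean, so every star in the pieces counts toward this defect. Hence $\bar\alpha_{j+1}\le\gamma\bar\alpha_j+r\eta$. Since $\bar\alpha_0\le\eta$, it follows that $\bar\alpha_j\le2r\eta$ for all $j\le p$.

By (3) and the triangle inequality, $x_{\nu1}\cdots x_{\nu r}$ has defect at most
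$$\theta_\nu=\frac1r\sum_{t}\varepsilon_{\nu t}+\gamma\alpha_\nu+r\eta$$
from $\mathrm{Ref}_1(z_\nu)$.

At depth $p$ we have $\varepsilon_\nu=0$. If $\varepsilon_{\nu t}\le\gamma$ for all $t$, then $\theta_\nu\le3\gamma<1/128$, and Lemma 2 gives $\varepsilon_\nu\le\gamma\theta_\nu\le\gamma$. By induction toward the root, the inequality $\varepsilon_\nu\le\gamma\theta_\nu$ therefore holds for every $\nu$ of depth less than $p$. Averaging it over depth $j$ gives
$$\bar\varepsilon_j\le\gamma\,(\bar\varepsilon_{j+1}+2r\eta).$$
Thus $\bar\varepsilon_0\le r\eta$. Adding $\operatorname{def}(z,x)\le\eta$ completes the proof. ∎

For $\sigma\in[r]^q$, let *column* $\sigma$ be the family of cells $(c_{\nu\sigma1\cdots1})_{\nu\in[r]^p}$, where the index ends in $e$ ones.

**Lemma 5.** At least three quarters of the columns are Boolean, and every Boolean column is a completion of $(z_\nu)_{\nu\in[r]^p}$.

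*Proof.* From depth $p$ onward, the inputs have length one and are never altered. A Boolean input therefore reaches all its descendants unchanged, which proves the second claim.

If an input is $*$, at least one of its first two versions is Boolean. Hence at most half of its calls receive $*$. For each $\nu\in[r]^p$, it follows that $z_{\nu\sigma}=*$ for at most a fraction $2^{-q}$ of all $\sigma$. A union bound over $\nu$ shows that at most a fraction $r^p2^{-q}=1/4$ of the columns contain a star. ∎

### F. Proof of Theorem 1

Let $M=r^q$ be the number of columns. The program first runs the loading procedure, whose last step also writes the head $00$. It then uses passes to run the following straight-line program, with the cells outside the columns as workspace.

1. For every column $\sigma$, evaluate $F\circ\mathcal D$ on that column. Call the result $y_\sigma$.
2. Evaluate the majority of the $y_\sigma$ by a monotone circuit of AND and OR gates.

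For the second stage, let $m_{i,j}$ indicate that at least $j$ of the first $i$ results equal 1. The recurrence $m_{i,j}=m_{i-1,j}\vee(m_{i-1,j-1}\wedge y_i)$ gives a monotone circuit with $O(M^2)$ gates. A final pass copies the answer into the first position of the head, which is the designated position.

Apply Lemma 1 to this program, and put $\delta_0=\min\{\delta_1,\gamma/(rC_1)\}$. Then (2) holds for every $\delta\le\delta_0$.

Suppose that $F$ is constant within distance $(r+1)C_1\delta n$ of $x$. By Lemmas 4 and 5, at least three quarters of the $y_\sigma$ are Boolean and equal to $F(x)$.

In three-valued logic, a circuit of AND and OR gates returns 1 if it does so when all stars are replaced by 0. It returns 0 if it does so when all stars are replaced by 1. Both facts follow by induction over the gates. The majority circuit therefore returns $F(x)$, and by Lemma 1 so does $\hat F$. It remains to bound the size.

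### G. Computational Complexities

The map $\mathcal D$ has a circuit of size $O(r^p)$, because its levels have geometrically decreasing lengths and each output bit of $\mathrm{Dec}_1$ depends on boundedly many bits. The straight-line program thus has
$$S=M\cdot O(r^p+s)+O(M^2)$$
instructions. Both $r^p$ and $M$ are fixed powers of $n$, up to constant factors, so $S=\mathrm{poly}(n,s)$.

Let $e$ be the least integer with $r^e>S$. Then there are at least $S$ workspace cells, and $H=O(\log(n+s))$. The program has $J=2S+2$ procedures, and its registers have length at most $L=(a_2r)^H$. The bound $JLc^{H+1}$ of Lemma 1 is therefore polynomial in $n+s$, as is the construction time. Choosing $C$ large enough proves Theorem 1. ∎

## V. Running Recursive Programs on Faulty Circuits

We now prove Lemma 1. At first we allow gates whose fan-in is bounded by a constant depending on $k,\Delta,\rho,r$. The last subsection reduces the fan-in to two.

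Apply Lemma 2 with $A=6r$, and use the resulting maps $\mathrm{Enc}_3$ and $\mathrm{Dec}_3$ on Boolean strings only. Let $a_3$ be their expansion factor, and put
$$w_j=L\,(2a_3)^j .$$
The procedures of the program have depth 0, their calls have depth 1, and so on. Every input, output or saved register of a procedure at depth $j$ is held on $w_j$ wires. We pad each group with dummy registers so that it has exactly $\rho$ of them.

### A. Steps on Bundles

A register of length $\ell$ at depth $j$ is divided into $\ell$ *bundles* of $w_j/\ell$ wires. A bundle has value $b$ if at least $9/10$ of its wires equal $b$, and has value $*$ otherwise.

Put $\zeta=1/(8k)$ and $\tau_v=1/4+v/(2k)$ for $v=1,\dots,k$. Let $\mu$ be the fraction of ones in a bundle. Define its version $v$ to be 1 if $\mu>\tau_v+\zeta$, to be 0 if $\mu<\tau_v-\zeta$, and to be $*$ otherwise. The intervals $[\tau_v-\zeta,\tau_v+\zeta]$ are disjoint and lie inside $(1/10,9/10)$. Hence these versions satisfy item 1 of Definition 3.

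Suppose that a step writes a bundle of $m'$ wires that depends on a bundle of $m$ wires. Both sizes are powers of two. The restriction on lengths in Definition 3 gives $m'\ge m/R$, where $R=2a_3\Delta$.

Place an expander with $\lambda^2=\zeta^2/(20\Delta R)$ on the $m$ wires. Assign a vertex to each of the $m'$ new wires, as evenly as possible. Each new wire estimates $\mu$ by the average over the neighbors of its vertex. By (1), the estimate errs by $\zeta$ or more at no more than a fraction $1/(20\Delta R)$ of the vertices. This happens, therefore, for at most a fraction $1/(20\Delta)$ of the new wires.

Each new wire compares its estimates with the relevant thresholds $\tau_v$ and applies the prescribed Boolean function. This is a map of bounded fan-in. At least $19/20$ of the new wires have all their estimates accurate, and these wires evaluate the function on a completion of the versions. So if item 2 of Definition 3 prescribes a value $b$, then at least $19/20$ of the new wires equal $b$.

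Suppose now that the following condition holds:

> **(P)** Between being computed and being read, each group changes in at most a fraction $2\delta$ of its wires.

Then each register changes in at most a fraction $2\rho\delta$ of its wires. A bundle loses its prescribed value only if more than $1/20$ of its wires change. This happens to at most a fraction $40\rho\delta$ of the bundles in a register. Under (P), the bundle values at the times they are read thus form an execution with $\eta=40\rho\delta$.

### B. Protecting Saved Groups

We arrange (P) by making every call carry a Boolean string, its *backlog*. The circuit for a procedure at depth $j$ maps an input group and a backlog to an output group and a backlog. Each of these occupies $\rho w_j$ wires.

For height 0, the circuit is one layer, which performs the step and copies the backlog. For greater height, it consists of layers $\Lambda_0,\dots,\Lambda_r$, separated by the circuits of the $r$ calls.

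- Layer $\Lambda_0$ performs $\phi_0$, obtaining a saved group $y$ and the input group of call 1. It emits this input group and $\mathrm{Enc}_3(\beta y)$, where $\beta$ is the backlog.
- For $t\ge1$, layer $\Lambda_t$ applies $\mathrm{Dec}_3$ to the backlog returned by call $t$. This gives possibly altered copies of $\beta$ and $y$. The layer then performs $\phi_t$ on this copy of $y$ and the output of call $t$.
- If $1\le t<r$, layer $\Lambda_t$ emits the input group of call $t+1$, together with the encoding under $\mathrm{Enc}_3$ of the recovered $\beta$ and the new saved group. Layer $\Lambda_r$ emits the output group and the recovered $\beta$.

The encoded string has length $2a_3\rho w_j=\rho w_{j+1}$, as a backlog at depth $j+1$ must. Each $\Lambda_t$ is a composition of at most three maps of bounded fan-in, so it can be a single layer.

**Lemma 6.** Let $\delta\le1/768$. In every $\delta$-faulty run, the backlog returned by a procedure differs from the one it received in at most a fraction $4\delta$ of positions. Moreover, (P) holds.

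*Proof.* Every layer consists of a group and a backlog of equal size. The faults in that layer change at most a fraction $2\delta$ of either. This proves (P) for input and output groups, and it proves the first claim for height 0.

For greater height, use induction. The string $\mathrm{Enc}_3(\beta y)$ changes in at most a fraction $2\delta$ when it is emitted, and in at most a further fraction $4\delta$ during the call. Since $6\delta\le1/128$, Lemma 2 shows that decoding recovers $\beta y$ with error fraction at most $\delta/r$. Each of $\beta$ and $y$ therefore changes in at most a fraction $2\delta/r$.

This proves (P) for saved groups. Over the $r$ calls, $\beta$ changes in at most a fraction $2\delta$. The faults in $\Lambda_r$ add at most another $2\delta$. ∎

### C. Input, Output and Fan-In

Layer 1 has $2\rho w_0$ gates. Its first register holds $w_0/n$ copies of each input bit, and its other gates are zero. A bundle of that register fails to have the value $x_i$ only if input $i$ is faulty or more than a tenth of the bundle is faulty. Its defect from $x$ is therefore at most $\delta+20\rho\delta\le40\rho\delta$. The circuits of the $J$ procedures follow in order.

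We then shrink the designated bundle to one wire, by layers that contain nothing else. Each layer has half as many wires as the bundle before it. Each wire estimates the previous fraction of ones as in Section V-A, and compares the estimate with $1/2$.

If the previous bundle has value $b$, then at least $19/20$ of the new wires compute $b$. At least $9/10$ of them equal $b$ after the faults, since $\delta\le1/20$. By induction, the last wire equals $b$.

A procedure of height $H$ has at most $(3r)^H$ layers, each of width at most $2\rho w_H$. This gives the size bound of Lemma 1 for a suitable $c$.

Finally, replace every gate by its own formula of fan-in two, padded to a complete binary tree of a common constant depth $t$. A layer of $w$ gates becomes $t$ layers of at most $2^tw$ gates each, and a fault in them affects only one original gate. Every $\delta$-faulty run of the new circuit is thus a $(t2^t\delta)$-faulty run of the old one. The size grows by a constant factor. Lemma 1 follows with $C_1=40\rho\,t2^t$ and $\delta_1=1/(768\,t2^t)$. ∎

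## VI. Converses

### A. Proof of Theorem 2

Take a circuit of size $S_\delta(f)$ that solves $f$ under faults. Let $x\in X_b$, and let $x'$ be within distance $\delta n$ of $x$. The adversary may change $x$ to $x'$ in layer 0 and do nothing else. Hence the fault-free circuit outputs $b$ on $x'$, which shows that $B_\delta(f)\le S_\delta(f)$. The upper bound is Theorem 1, applied to a circuit of size $B_{C\delta}(f)$.

The quantity $B_\theta(f)$ is finite exactly when $2\lfloor\theta n\rfloor<d(f)$. Thus $S_\delta(f)$ is finite when $\delta\le\delta_0$ and $\delta<d(f)/(2Cn)$. The lower bound holds for every $\delta$, so $S_\delta(f)$ is infinite when $\delta\ge d(f)/n$. Since $d(f)\le n$, the supremum is $\Theta(d(f)/n)$. ∎

### B. Proof of Theorem 3

Suppose that such a circuit exists. Each of its possible outputs determines a unique nearby codeword. Two possible outputs that differ in at most one bit determine the same codeword, since their codewords are at distance less than $D$. Let $N_t$ be the width of layer $t$.

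*Case 1: some $N_t<32/\delta^2$.* The fault-free circuit then has at most $2^{32/\delta^2}$ distinct outputs. For large $n$, the Gilbert–Varshamov bound provides more than this many inputs at pairwise distance greater than $n/5$. Two of them have the same output, and hence the same codeword $c$. The string $\pi(c)$ cannot be within $n/10$ of both.

*Case 2: all $N_t\ge32/\delta^2$.* Put $b_t=\lfloor\delta N_t\rfloor$, so that $b_t\ge\delta N_t/2\ge16/\delta$. Call a gate in layer $t<T$ *heavy* if it feeds more than $b_{t+1}/2$ gates. All other gates are *light*. Since the fan-in is at most two, the number of heavy gates in layer $t$ is at most
$$4N_{t+1}/b_{t+1}\le8/\delta\le b_t/2 .$$

Consider the runs in which the adversary, in every layer $t$, sets all heavy gates to 0 and flips at most $b_t/2$ light gates. These runs are $\delta$-faulty. Let $R_t$ be the set of states of layer $t$ that they reach, over all inputs. We claim that $R_t$ is connected under single-bit changes.

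The set $R_0$ is a subcube, so it is connected. For $y\in R_{t-1}$, let $g(y)$ be the state of layer $t$ computed from $y$, with its heavy gates set to 0. Let $U(y)$ be the set of states obtained from $g(y)$ by flipping at most $b_t/2$ light gates. Each $U(y)$ is connected, and $R_t$ is their union.

Adjacent states $y,y'\in R_{t-1}$ differ in one light gate. That gate feeds at most $b_t/2$ gates, so $g(y')\in U(y)\cap U(y')$. Connectivity therefore passes from $R_{t-1}$ to $R_t$, which proves the claim.

It follows that all outputs in $R_T$ determine the same codeword $c$. But $R_T$ contains the output of a run on $0^n$ and the output of a run on $1^n$. The string $\pi(c)$ cannot be within $n/10$ of both. ∎

## VII. Concluding Remarks

We have shown that uncoded inputs are no obstacle to efficient computation under a constant fraction of adversarial faults per layer, beyond the margin that the first layer already forces. The proof applies error-reduction codes at every scale and computes around undecided bits, which Theorem 3 shows cannot be eliminated.

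The constants in our construction are very large, and we have not tried to reduce them. The depth is polynomial even when $F$ is shallow, because the recursive calls run one at a time. For symmetric functions, the circuits of [6] remain far smaller. It is open whether Theorem 1 holds with polylogarithmic depth overhead or with nearly linear size.
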